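\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation and terminology}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Nuc}{Nuc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Biv}{Biv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
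\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\kos}{/\!/}
\newcommand{\on}{\text{ on }}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\thom}{\mathrm{th}}
\newcommand{\tw}[1]{\langle #1\rangle}

\title{Grothendieck--Riemann--Roch for proper lci morphisms\\ of analytic adic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

A Riemann--Roch theorem measures how far the Chern character is from commuting with direct images. Grothendieck's original theorem concerned smooth quasi-projective varieties. In \cite{SGA6} the hypotheses moved from the spaces to the morphism: source and target may be singular, as long as the morphism is a projective local complete intersection (lci) and so has a virtual tangent bundle. The aim of this paper is to take the same step in adic geometry, for all proper lci morphisms. We start by recalling the $K$-theory involved and the theorem known for it.

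Perfect complexes on an adic space do not have localization sequences. Following Clausen and Scholze, Andreychev replaced them by the dualizable category $\Nuc(X)$ of nuclear sheaves, to which Efimov's continuous $K$-theory functor $K^{\mathrm{cont}}$ applies \cite{Ef1}.

\begin{definition}[{\cite[\S5]{And}}]
For a quasi-compact quasi-separated (qcqs) analytic adic space $X$, the non-connective $K$-theory spectrum of $X$ is $K(X)=K^{\mathrm{cont}}(\Nuc(X))$.
\end{definition}

Fix a prime $p$ and write $\Z_p(m)=R\varprojlim_k\mu_{p^k}^{\otimes m}$ and $\Q_p(m)=\Z_p(m)[1/p]$. Adapting the method of \cite[Lecture 15]{CS2}, Andreychev proved the following.

\begin{theorem}[{\cite[Satz 6.1]{And}}]\label{old}
Let $S$ be a qcqs noetherian analytic adic space of finite Krull dimension whose Galois sites have bounded virtual $p$-cohomological dimension. Suppose that $p$ is invertible in $\cO_S^+$. If $f\colon X\to Y$ is a morphism between smooth proper $S$-spaces, then
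\[\ch(f_!(-))\Td(Y)=f_*(\ch(-)\Td(X))\]
as maps, on the \'etale site of $S$, from the $K$-theory of $X$ to the $\Q_p$-cohomology of $Y$.
\end{theorem}

There are three kinds of restriction here. The condition on $\cO_S^+$ excludes the $p$-adic \'etale cohomology of $p$-adic spaces. The finiteness conditions on $S$ exclude most perfectoid bases. The conditions on $X$ and $Y$ exclude, for instance, a semistable family over a disc. Our main result removes all three.

\begin{theorem}\label{main}
Let $f\colon X\to Y$ be a proper lci morphism of analytic adic spaces, of virtual dimension $d$ and with tangent complex $\TT_f$. Suppose that $Y$ is quasi-compact and that $p$ is invertible in $\cO_Y$. There is a Gysin map
\[[f]\colon f_*\Z_p(d)[2d]\longrightarrow\Z_p,\]
defined in terms of \'etale cohomology and compatible with arbitrary base change, for which the following diagram of \'etale presheaves of spectra on $Y$ commutes:
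\[
\begin{tikzcd}[column sep=large]
f_*K_X\arrow[r,"f_!"]\arrow[d,"\Td(\TT_f)\ch(-)"'] & K_Y\arrow[d,"\ch"]\\
\prod_m f_*\Q_p(m)[2m]\arrow[r,"{[f]}"] & \prod_m\Q_p(m)[2m].
\end{tikzcd}
\]
If $Y$ is locally noetherian, then $[f]$ is the usual trace when $f$ is smooth and the usual cycle class when $f$ is a closed immersion.
\end{theorem}

Properness is meant in Huber's sense, and lci morphisms over a non-noetherian base are defined by Koszul complexes (Definition~\ref{deflci}). We do not assume that $f$ is flat, that it factors through a smooth morphism, or that $\TT_f$ has a global resolution. The remaining condition on $p$ is the one that makes the Tate twists local systems. Theorem~\ref{GRR} is somewhat more general: it allows derived morphisms, stacks as bases, and partially proper morphisms with compact supports.

Two obstacles stand in the way. First, when $p$ is the residue characteristic, the closed disc has infinite cohomology and local Poincar\'e duality fails on the small \'etale site; see \cite{LRZ}. Second, an lci morphism comes only with local embeddings into smooth spaces, and local identities between maps of spectra need not glue.

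We meet both obstacles by treating direct images as bivariant classes in the spirit of \cite{FM}, that is, as operations defined coherently after every base change. For such classes local duality does hold. Now let $F\colon X\times\A^1\to\cD$ be the deformation of $f$ to the zero section of its normal stack. The central result, Theorem~\ref{rigidity}, says that the bivariant classes of $F$ form a free module of rank one over the cohomology of $X$. This is a local assertion, so it can be checked in local embeddings. A generator of the module gives the Gysin map. The $K$-theoretic direct image is a multiple of this generator, and the factor can be computed on the normal stack.

Let us record what we take from earlier work, apart from \cite{And}. Li, Reinecke and Zavyalov \cite{LRZ} construct traces for smooth morphisms and cycle classes for lci immersions of locally noetherian adic spaces, including in the residue characteristic. Our duality lemma uses the diagonal argument of \cite{Za,LRZ}. The deformation $\cD$ is due to Khan and Rydh. Khan \cite{Kh} uses it to construct fundamental classes and to prove Riemann--Roch formulas for derived algebraic stacks. Porta and Yu \cite{PY} carry the fundamental classes over to rational rigid analytic motives, in which the closed disc is contractible. Recent foundational work on the $K$-theory of adic spaces includes \cite{Ef2,DYZ}. We use Efimov's continuity theorem from \cite{Ef2}, together with results of \cite{BCM,CMM,LT}. The appendix adapts a gluing argument of Temkin \cite{Te}.

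The paper is organized as follows. Section~2 sets up a category of derived adic spaces in which lci morphisms admit all base changes. Section~3 constructs direct images on $K$-theory. Section~4 defines the Chern character without finiteness hypotheses and converts these direct images into bivariant classes. Section~5 proves the rigidity theorem and defines the Gysin map. Section~6 proves the Riemann--Roch formula. The appendix supplies the local embeddings.

\medskip\noindent\textbf{Suggestions for reading.} A reader willing to accept Theorems~\ref{charts} and~\ref{tau} can go directly to Sections~5 and~6.

\section{Derived Tate rings and their gluing}

We need to base change lci morphisms freely. A classical base change may fail to be lci, and over a non-noetherian base it may fail to be sheafy. Both problems disappear if quotients are taken in the derived sense. General frameworks for this are developed in \cite{CS1,RC}. We only need Koszul quotients of ordinary Tate rings, which can be treated directly.

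\begin{notation}\leavevmode
\begin{enumerate}
\item Tate rings are complete, not necessarily sheafy, and $p$ is invertible in them. We fix a cut-off cardinal.
\item Functors are derived, and tensor products of condensed modules are solid. We put $O=\Z[[\varpi]]$.
\item $\A^n$ is the analytic affine space and $\B^n$ the closed unit polydisc. An open subset is \emph{wide} if it is stable under specialization.
\end{enumerate}
\end{notation}

For a Tate pair $(B,B^+)$ and a tuple $h\in B^c$, let $B\kos h$ be the animated condensed ring $B\otimes_{\Z[x_1,\dots,x_c]}\Z$, where $x_i\mapsto h_i$ in $B$ and $x_i\mapsto0$ in $\Z$.

\begin{definition}
A \emph{derived Tate ring} is an animated condensed ring $A$ admitting a presentation $A\cong B\kos h$. Its \emph{classical quotient} $A^\cl=B/\overline{(h)}$ is the universal Tate ring under $A$. A \emph{derived Tate pair} consists of $A$ and a subring $A^+\subset A^\cl$ which, for some presentation, is the integral closure of the image of $B^+$. \emph{Affinoids} are the objects of the opposite category of derived Tate pairs. The underlying topological space of an affinoid is $\Spa(A^\cl,A^+)$.
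\end{definition}

By an element of $A$ we mean an element of $B/(h)$. If $B_0$ is a ring of definition containing a pseudo-uniformizer $\varpi$, then $\overline{(h)}\subset(h)+\varpi^kB_0$ for every $k$. Hence the kernel of $B/(h)\to A^\cl$ is a henselian ideal. In particular, units are detected in $A^\cl$, and $A$ and $A^\cl$ have the same finite \'etale algebras. We put $A\tw x=B\tw x\kos h$.

\begin{lemma}\label{basics}
Let $(A,A^+)$ be a derived Tate pair.
\begin{enumerate}
\item If an element $b$ of $A$ maps to $A^+$, then $A\tw x\kos(x-b)=A$.
\item Every morphism $A\to A'$ of derived Tate rings is a morphism of nuclear $O$-algebras for a suitable pseudo-uniformizer $\varpi$.
\item $A\tw x$ is an idempotent $A[x]$-algebra. It is independent of the presentation and commutes with base change.
\item Rational subsets are represented by affinoids whose rings are idempotent $A$-algebras. The \v Cech complex of a finite rational cover computes $A$.
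\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lift $b$ to $B$. There is a monic $Q\in B^+[x]$ with $Q(b)\in\overline{(h)}$. After changing its constant term, $Q(b)\in(h)$. So $B[x]\to A$ factors through $B[x]/Q$, which equals $B\tw x\kos Q$ by Weierstrass division.

(ii) Write $A=B\kos h$ and $A'=B'\kos h'$, with pseudo-uniformizers $\varpi\in B$ and $\varpi'\in B'$. After replacing $\varpi$ by a power, its image lies in an annulus $|\varpi'|^M\le|u|\le|\varpi'|$. Let $B''$ be the Tate ring of this annulus over $B'$. By (i) we have $A'=B''\kos(h',u-\varpi)$, and $u$ is a pseudo-uniformizer of $B''$. The morphism is $O$-linear because $O$ is an idempotent solid $\Z[\varpi]$-algebra. The rings $B$ and $B''$ are nuclear over $O$ by \cite[Satz 3.13]{And}, hence so are $A$ and $A'$.

(iii) By nuclearity, $B\tw x=B\otimes_OO\tw x$ for every choice of pseudo-uniformizer. The choice $\varpi'$ shows that $B'$ and $B''$ give the same $A'\tw x$. The choice $u$ then shows that $A'\tw x=A'\otimes_AA\tw x$. Applied to the identity, this gives independence of the presentation. Idempotence follows from $O\tw{x,y}\kos(x-y)=O\tw x$.

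(iv) By (i) and (iii), the subset $\{|a_i|\le|b|\}$ is represented by the idempotent algebra
\[A\tw{x_1,\dots,x_r}\kos(bx_i-a_i)=A[1/b]\otimes_{A[x_1,\dots,x_r]}A\tw{x_1,\dots,x_r}.\]
By Tate's reduction \cite[\S2.4]{KL}, it suffices to check descent for simple Laurent covers. These are obtained by base change along $B[x]\to A$ from the exact sequence
\begin{equation}\label{laurent}
0\to B[x]\to B\tw x\oplus B\tw{x^{-1}}[x]\to B\tw{x^{\pm1}}\to0.\qedhere
\end{equation}
\end{proof}

A \emph{stack} is a sheaf of anima on affinoids for the topology of rational covers. A \emph{space} is a stack covered by affinoid open subfunctors. Analytic adic spaces on which $p$ is invertible are spaces, since for sheafy rings the localizations in (iv) are the classical ones \cite[Lecture XIV]{CS1}. Zero loci are always derived.

\begin{definition}\label{deflci}
Let $T$ be affinoid and let $g\colon V\to T$ be a morphism of spaces.
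\begin{enumerate}
\item $g$ is \emph{lci of virtual dimension $d$} if $V$ is locally the zero locus of $n-d$ functions on an open subset of some $\A^n_T$.
\item $g$ is \emph{partially proper} if $V$ is quasi-separated and $V(k,k^+)=V(k,k^\circ)\times_{T(k,k^\circ)}T(k,k^+)$ for every affinoid field $(k,k^+)$. It is \emph{proper} if moreover $V$ is quasi-compact.
\item A \emph{chart} is a wide open $U\subset V$, identified over $T$ with the zero locus of finitely many functions on a wide open $W\subset\A^n_T$.
\end{enumerate}
A morphism of stacks has one of the properties in (i) and (ii) if all its base changes to affinoids do.
\end{definition}

For locally noetherian adic spaces these are the usual notions of lci and (partially) proper morphism, see \cite[\S1.3]{Hu}. Idempotent algebras have trivial cotangent complex. So an lci morphism has a perfect cotangent complex $\LL_g$, given locally by the Jacobian $\cO^{n-d}\to\cO^n$. Its dual is denoted by $\TT_g$.

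We call a morphism of stacks $g\colon V\to S$ \emph{admissible} if it is partially proper and lci, and the ranks of $\pi_0\LL_g$ at the points of $V$ are bounded. Its fibre dimensions are then bounded as well. A proper lci morphism with quasi-compact target is admissible.

For $V$ admissible over an affinoid, let $\Phi(V)$ be the directed set of quasi-compact closed subsets of $V$ with retrocompact complement. The following theorem is proved in the appendix.

\begin{theorem}\label{charts}
Let $V$ be admissible over an affinoid. Then $V$ is covered by charts. Every wide open neighbourhood of a point contains a member of $\Phi(V)$ which is a neighbourhood of that point.
\end{theorem}

Base changes of charts are charts, and so are wide open subsets of charts.

\begin{definition}
Let $g\colon V\to S$ be admissible and let $M$ be a sheaf of spectra on affinoids over $V$. The \emph{direct image with compact supports} is the presheaf on affinoids over $S$ given by
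\[(g_cM)(T)=\colim_{Z\in\Phi(V_T)}M(V_T\on Z),\qquad M(V_T\on Z)=\fib\bigl(M(V_T)\to M(V_T\setminus Z)\bigr).\]
\end{definition}

If $g$ is proper, then $g_c=g_*$. By Theorem~\ref{charts}, every quasi-compact subset of $V_T$ lies in a member of $\Phi(V_T)$. It follows that $(gi)_c=g_ci_*$ for $i$ proper, and that the preimages of the members of $\Phi(V_T)$ are cofinal in $\Phi(V_{T'})$ for every $T'\to T$. The same theorem shows that, for wide opens $U_1,U_2$, the sets $Z_1\cup Z_2$ with $Z_i\in\Phi(U_i)$ are cofinal in $\Phi(U_1\cup U_2)$. The sets $Z_1\cap Z_2$ are cofinal in $\Phi(U_1\cap U_2)$. So $U\mapsto(g|_U)_cM$ satisfies Mayer--Vietoris. It also commutes with filtered unions, and is therefore a \emph{cosheaf on wide opens}.

\section{Nuclear sheaves and direct images}

Continuous $K$-theory is functorial for \emph{strongly continuous} functors, that is, for left adjoints whose right adjoint preserves colimits. In this section we check that direct images along admissible morphisms are of this kind.

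For a derived Tate ring $A$, let $\Nuc(A)$ be the category of nuclear solid $A$-modules. By Lemma~\ref{basics}(ii) and the proof of \cite[Lemma 4.5]{And}, it equals $\Mod_A(\Nuc(O))$. It is therefore dualizable \cite[Satz 3.17]{And}, and pullback functors are strongly continuous. By Lemma~\ref{basics}(iv), $\Nuc$ is a sheaf whose restriction functors to rational subsets are smashing localizations.

The gluing results \cite[Lemma 2.12, Satz 2.14]{And} now apply. Let $V$ be a qcqs space and $Z\subset V$ a closed subset with quasi-compact complement. Then
\[\Nuc(V\on Z)\to\Nuc(V)\to\Nuc(V\setminus Z)\]
is a Verdier sequence of dualizable categories and strongly continuous functors. Its first term depends only on a neighbourhood of $Z$. Thus $K=K^{\mathrm{cont}}(\Nuc(-))$ is a sheaf of $\mathbb E_\infty$-rings on affinoids, and $K(V\on Z)=K^{\mathrm{cont}}(\Nuc(V\on Z))$.

\begin{theorem}
Let $g\colon V\to T$ be admissible with $T$ affinoid, and let $Z\in\Phi(V)$. Then $g_*\colon\Nuc(V\on Z)\to\Nuc(T)$ is $\Nuc(T)$-linear, commutes with base change, and is strongly continuous.
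\end{theorem}

\begin{proof}
On a quasi-compact open neighbourhood of $Z$, the functor $g_*$ is a finite limit of direct images from affinoids. These are forgetful functors between module categories. By Lemma~\ref{basics}(iii), $g_*$ therefore preserves colimits, is linear, and commutes with base change.

For strong continuity we may enlarge $Z$. By Theorem~\ref{charts} we may then assume that $Z$ is a finite union of sets $Z_i\in\Phi(U_i)$ for charts $U_i$. The right adjoints of the inclusions $\Nuc(V\on Z_i)\to\Nuc(V\on Z)$ preserve colimits and are jointly conservative. So it suffices to treat each $Z_i$.

We may thus assume that $V$ is the zero locus of a tuple $h$ on a wide open $W\subset\A^n_T$, and that $Z=V\cap Z'$ with $Z'\in\Phi(W)$. Then $g_*$ factors as
\[\Nuc(V\on Z)\to\Nuc(W\on Z')\to\Nuc((\PP^1)^n_T)\to\Nuc(T).\]
The first functor forgets the action of the dualizable algebra $\cO\kos h$, so it is strongly continuous. The second is the first functor of a Verdier sequence as above. For the third, \eqref{laurent} says that the two unit discs form a cover of the algebraic projective line by idempotent algebras. Hence
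\[\Nuc((\PP^1)^n_T)=\Nuc(T)\otimes_{\Z}D_{\mathrm{qc}}((\PP^1_\Z)^n).\]
The third functor is thus a base change of the algebraic direct image, which preserves perfect complexes.
\end{proof}

\begin{construction}
Let $g\colon V\to S$ be admissible. Since the base change transformations are invertible, the functors $g_*$ are natural in the pair $(T\to S,\ Z\in\Phi(V_T))$. Put $LK=L_{K(1)}K$. Applying $K^{\mathrm{cont}}$ or $L_{K(1)}K^{\mathrm{cont}}$ and taking the colimit over $Z$, we get maps of presheaves
\[g_!\colon g_cK\to K,\qquad g_!\colon g_cLK\to LK,\]
which are linear over $K$ and $LK$ respectively. They are compatible with base change and with restriction to wide opens of $V$. Moreover $(gi)_!=g_!\circ g_c(i_!)$ for proper admissible $i$.
\end{construction}

\section{\texorpdfstring{$K$}{K}-theory, \'etale cohomology and the Chern character}

In \cite{And}, the assumption that $p$ is a unit in $\cO^+$ serves to compute the stalks of $K$-theory. We first compute these stalks without it. We then construct the Chern character and transport $g_!$ to \'etale cohomology. Thomason's descent theorem \cite{Th} will be needed only on geometric fibres, and this is why no finiteness condition on the base appears. We write $K^\alg$ for the non-connective $K$-theory of abstract rings.

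\begin{theorem}\label{continuity}\leavevmode
\begin{enumerate}
\item Let $(R_i)$ be a filtered system of $\varpi$-complete, $\varpi$-torsion free $O$-algebras with $\varpi\in pR_i$. Let $\widehat R$ be the completion of their colimit. Then $\colim K(R_i[1/\varpi])/p\simeq K(\widehat R[1/\varpi])/p$.
\item For a derived Tate ring $A$ we have $K(A)/p\simeq K(A^\cl)/p$.
\item For a non-archimedean field $k$ we have $K^\alg(k)/p\simeq K(k)/p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $R$ be $\varpi$-torsion free with $\varpi\in pR$, not necessarily complete. Efimov's continuity theorem \cite{Ef2} and localization give a cofibre sequence
\begin{equation}\label{efimov}
K^\alg(R\on\varpi)\to\varprojlim_nK^\alg(R/\varpi^n)\to K(\widehat R[1/\varpi]),
\end{equation}
see \cite[Satz 5.8 and (5.9)]{And}. Here the first two terms do not change under completion of $R$. The first commutes with filtered colimits in $R$, so we consider the second.

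The tower $(\varpi^nR)_n$ is pro-zero after derived reduction mod $p$. Hence $R^{\otimes r}\to((R/\varpi^n)^{\otimes r})_n$ is a pro-equivalence mod $p$ for each $r$, the tensor powers being taken over the sphere. By connectivity, $\mathrm{THH}(R)/p=\varprojlim\mathrm{THH}(R/\varpi^n)/p$, and the same follows for $\mathrm{TC}$ (compare \cite[\S5]{CMM}). The fibre $K^{\mathrm{inf}}$ of the cyclotomic trace is nil-invariant. We obtain a fibre sequence
\[K^{\mathrm{inf}}(R/\varpi)/p\to\varprojlim_nK^\alg(R/\varpi^n)/p\to\mathrm{TC}(R)/p.\]
Both ends commute with filtered colimits, because $\mathrm{TC}/p$ does \cite[Theorem G]{CMM}.

(ii) We use a Calkin algebra, as in \cite[\S7]{Ef2}. Let $\Pi=\prod_{\mathbb N}O$. The category $\Nuc(O)$ lies in the stable subcategory generated under colimits by the compact projective module $\Pi$. The inclusion has a colimit-preserving right adjoint $M\mapsto M^{\mathrm{tr}}$ with $\Hom(\Pi,M^{\mathrm{tr}})=(\Pi^\vee\otimes M)(*)$; see the proofs of \cite[Lemma 3.8, Satz 3.17]{And}. For any connective algebra $A$ in $\Nuc(O)$ we get a Verdier sequence
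\[\Mod_A(\Nuc(O))\to\Mod(E_A)\to\Mod(E_A'),\]
where $E_A=\Hom(\Pi,\Pi\otimes A)$ and $E_A'=\cofib((\Pi^\vee\otimes\Pi\otimes A)(*)\to E_A)$. Both expressions are exact in $A$ and preserve connectivity.

On connective $\Z[1/p]$-algebras, $K^\alg/p$ is truncating, and hence satisfies excision \cite[Theorem 3.3]{LT}. Let $A=B\kos h$. Then $K(A)/p=K(\pi_0A)/p$. Moreover, for $\bar A=\pi_0A$ or $\bar A=A^\cl$, the spectrum $K(\bar A)/p$ is the pushout of
\[K(B)/p\leftarrow K(B\times_{\bar A}B)/p\to K(B)/p.\]
The two fibre products are the Tate rings $B\oplus J$ and $B\oplus\bar J$, where $J=(h)$ carries the quotient topology from $B^c$ and $\bar J$ is its closure in $B$. (This also shows that $\pi_0A$ is nuclear.) The ring $B_0\oplus(J\cap B_0)$ is a filtered union of rings of definition of the first, and its completion is a ring of definition of the second. So (i) applies.

(iii) By \eqref{efimov} and the proof of (i), the cofibre of the map in question is that of $K^{\mathrm{inf}}(k^\circ)/p\to K^{\mathrm{inf}}(k^\circ/\varpi)/p$. Neither ring has negative $K$-groups, so this cofibre vanishes by \cite[Theorem A]{CMM}.
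\end{proof}

\begin{notation}\leavevmode
\begin{enumerate}
\item The \'etale topology on affinoids is generated by rational covers and finite \'etale covers. An affinoid and its classical quotient have the same small \'etale site.
\item For a stack $S$, let $\Sh(S)$ be the category of $p$-complete \'etale hypersheaves of spectra on \emph{all} affinoids over $S$. Presheaves such as $g_cK$ are tacitly replaced by their images in $\Sh(S)$. Equivalences are detected mod $p$ on the stalks at geometric points $\Spa(C,C^+)\to T$ of affinoids $T$ over $S$. An object $M$ is \emph{$r$-connective} if all stalks of $M/p$ are.
\item We put $\Lambda=\Z_p$ and $M\tw m=M(m)[2m]$, and
\[H(S)=\prod_m\bigl(H^{2m}(S,\Lambda(m))\otimes\Q\bigr).\]
For $V$ locally closed in $S$, we write $\Lambda_V$ for the extension by zero.
\item The \emph{isogeny category} is the homotopy category of $\Sh(S)$ with Hom groups tensored with $\Q$.
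\end{enumerate}
\end{notation}

Rational subsets and finite \'etale algebras over a completed filtered colimit descend to a finite stage \cite[Proposition 5.4.53]{GR}. So \'etale cohomology mod $p$ has the continuity property of Theorem~\ref{continuity}(i). Now index the \'etale neighbourhoods of a geometric point $\Spa(C,C^+)$ together with their rings of definition inside $\cO^+$. The completed colimit of these rings is $C^+$. Consequently, for a qcqs lci morphism, \emph{the stalk of a direct image mod $p$ is the value on the classical geometric fibre}. This holds for \'etale cohomology, and by Theorem~\ref{continuity} it holds for $K$ and $LK$.

\begin{lemma}\label{etale}
Let $S$ be a stack.
\begin{enumerate}
\item Let $\pi$ be a projective bundle of dimension $n$ over $S$, and let $M$ be a twist of $\Lambda_V$ with $V$ Zariski closed in a wide open of $S$. The powers of $\xi=c_1(\cO(1))$ induce an equivalence $\bigoplus_{i=0}^nM\tw{-i}\simeq\pi_*\pi^*M$.
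\item If $P\to S$ is a torsor under a vector bundle, then $\Gamma(S,\Lambda\tw m)\simeq\Gamma(P,\Lambda\tw m)$.
\item Let $N$ be a vector bundle of rank $c$ on $S$. The cohomology of $\PP(N\oplus\cO)$ with supports in the zero section injects into the cohomology without supports. It is free of rank one over the cohomology of $S$, on a class $\thom(N)$ with image $c_c(N(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\Spa(C,C^+)$ the sheaf $M$ is constant or zero. So on stalks this is the computation of the cohomology of $\PP^n_C$.

(ii) We may assume that $S$ is affinoid and $P=\A^1_S$, and work mod $p$. It suffices to show that the higher direct images from the discs of growing radius form pro-zero systems. Over $C$, a closed disc has no cohomology above degree one, and $H^1(\mu_p)=\cO^\times/(\cO^\times)^p$. A unit on the disc of radius $r$ is a constant times a function $u$ with $|u-1|<|p|^2$ on the disc of radius $|p|^2r$. It is therefore a $p$-th power on the smaller disc. This bound is uniform on $S$, since $p$ is invertible.

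(iii) The complement of the zero section is a line bundle over $\PP(N)$. Apply (i) and (ii).
\end{proof}

We turn to the Chern character. By Theorem~\ref{continuity} and Suslin's theorem, the stalks of $K/p$ and $LK/p$ are connective and periodic complex $K$-theory mod $p$. Let $KU$ be the image of $LK$ in $\Sh(S)$. Consider the sheaf $KU_p^\wedge$ on $B\Z_p^\times$ constructed in \cite[\S3]{BCM}. The ring map of \emph{loc.\ cit.}\ from its pullback along the cyclotomic character to $KU$ is an equivalence, because it is one on stalks. This extends \cite[Satz 5.15]{And}. Put
\[KU^{\le b}=\varprojlim_k\tau_{\le2b}(KU/p^k),\qquad KU^{[a,b]}=\fib(KU^{\le b}\to KU^{\le a-1}).\]
Then $KU^{\le b}/p=\tau_{\le2b}(KU/p)$ and $KU^{[m,m]}=\Lambda\tw m$. We shall repeatedly use the vanishing
\begin{equation}\label{vanish}
\pi_i\Hom(M,KU^{\le b})=0\quad\text{if $M$ is $r$-connective and $i>2b-r$.}
\end{equation}
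It shows, for example, that the product on $KU$ induces unique pairings between the truncations. It also shows that $K\to KU^{\le b}$ lifts uniquely to $KU^{[0,b]}$.

Since $\Z_p^\times$ is abelian, it acts on every sheaf on $B\Z_p^\times$. This gives an Adams operation $\psi$, a ring automorphism of $KU$ acting on $\Lambda\tw m$ by $(1+p)^m$. These eigenvalues are distinct. In the isogeny category, the eigenspaces of $\psi$ therefore give a splitting
\begin{equation}\label{split}
KU^{[a,b]}\cong\bigoplus_{m=a}^b\Lambda\tw m,
\end{equation}
which is compatible with products and with changes of $a$ and $b$.

We define $\ch_m\colon K\to\Lambda\tw m$ as the resulting component, and put $\ch_m=0$ for $m<0$. For a line bundle $\mathcal L$ we have $\ch(\mathcal L)=\exp c_1(\mathcal L)$. Indeed, by Kummer theory the universal line bundle is represented by Snaith's map $\mathbb S[B\mu_{p^\infty}]\to KU$. This map commutes with $\psi$, so $\ch_m(\mathcal L)$ is a locally constant multiple of $c_1(\mathcal L)^m$, and on stalks the factor is $1/m!$. The splitting in \cite[Satz 6.12]{And} is also $\psi$-equivariant, so we recover the Chern character of that paper. The Todd class of a perfect complex is defined by the usual universal polynomials in the $\ch_m$.

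\begin{lemma}\label{connectivity}
Let $g$ be admissible with fibres of dimension at most $n$. Then $g_cK$ is $(-n-1)$-connective, $g_cKU^{[a,b]}$ is $(2a-2n-1)$-connective, and the fibre of $g_cLK\to g_cKU^{\le b}$ is $(2b-2n+1)$-connective.
\end{lemma}

\begin{proof}
For each sheaf $M$ in question, a stalk of $g_cM/p$ is a filtered colimit of fibres of maps $M(V')/p\to M(V'')/p$, where $V''\subset V'$ are quasi-compact opens of a classical geometric fibre. These values do not depend on the rings $\cO^+$ (for \'etale cohomology see \cite[\S3.2]{Hu}). So we may regard $V'$ and $V''$ as rigid spaces of dimension at most $n$ over $C$.

The stalks of $K/p$ for the analytic topology are connective by Theorem~\ref{continuity}. A spectral space of dimension at most $n$ has homotopy dimension at most $n$ \cite[\S3]{CM}. This gives the first claim. The \'etale cohomological dimension of a qcqs rigid space of dimension at most $n$ over $C$ is at most $2n$ \cite[\S2.8]{Hu}, which gives the second. Finally, $LK$ is an \'etale hypersheaf on $V'$ by \cite[Satz 5.14]{And}. It is Postnikov complete by the same bound on the cohomological dimension. The third claim follows from the descent spectral sequence.
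\end{proof}

\begin{definition}
For $g\colon V\to S$ admissible, the spectra of \emph{bivariant classes} are the spectra of $\Lambda$-linear maps in $\Sh(S)$
\[\Biv^m(g)=\Hom_\Lambda(g_c\Lambda,\Lambda\tw m).\]
We put $H(g)=\prod_m(\pi_0\Biv^m(g)\otimes\Q)$.
\end{definition}

The factors with $m\ll0$ vanish by Lemma~\ref{connectivity}. Bivariant classes can be base changed, restricted to wide opens of $V$, and multiplied by cohomology classes of $V$. We use the same symbol for a class and for its Tate twists.

\begin{theorem}\label{tau}
Every admissible morphism $g$ has a class $\tau(g)\in H(g)$ with the following properties.
\begin{enumerate}
\item In the isogeny category, $\ch_m\circ g_!=\sum_{j\ge0}\tau_{m-j}(g)\circ g_c(\ch_j)$ for all $m$.
\item $\tau$ commutes with base change and with restriction to wide opens, and $\tau(\mathrm{id})=1$.
\item $\tau(gi)=\tau(g)\circ g_c\tau(i)$ for proper admissible $i$.
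\end{enumerate}
\end{theorem}

\begin{proof}
Let $e$ exceed the fibre dimensions of $g$. By Lemma~\ref{connectivity} and \eqref{vanish}, the composite
\[g_cLK\xrightarrow{g_!}LK\to KU^{\le b}\]
extends uniquely over $g_cKU^{\le b+e}$. For the same reason, the restriction of this extension lifts uniquely to a map
\[\theta\colon g_cKU^{[a,b+e]}\to KU^{[a-e,b]}.\]
Uniqueness shows that $\theta$ is compatible with changes of $a,b,e$, with base change, with restriction, and with composition as in (iii). Since $g_cK$ is $(-e)$-connective, uniqueness of lifts also shows that the following square commutes:
\[
\begin{tikzcd}
g_cK\arrow[r,"g_!"]\arrow[d]&K\arrow[d]\\
g_cKU^{[0,b+e]}\arrow[r,"\theta"]&KU^{[-e,b]}.
\end{tikzcd}
\]
For $r\gg0$ there are two maps
\[g_cKU^{[a,b+e]}\otimes KU^{[j,j+r]}\to KU^{[a+j-e,b+j]},\]
obtained by multiplying before or after applying $\theta$. They arise by unique extension and lifting from the two maps $g_cLK\otimes LK\to LK$. They agree because $g_!$ is $LK$-linear.

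Now pass to the isogeny category. By \eqref{split}, $\theta$ has components $\theta_{j,m}\colon g_c\Lambda\tw j\to\Lambda\tw m$. These are $\Lambda$-linear in a unique way. Indeed, the source is bounded below, the target is bounded above, and the fibre of $\Z\otimes_{\mathbb S}\Z\to\Z$ has finite homotopy groups. The compatibility with products says that $\theta_{j,m}=\theta_{0,m-j}\tw j$. So the classes $\tau_m(g)=\theta_{0,m}$ have the stated properties.
\end{proof}

\section{Bivariant classes and their rigidity}

It remains to compute $\tau(g)$. We first do this for morphisms that come with an embedding. We then show that the deformation to the normal stack has so few bivariant classes that the local fundamental classes glue.

An \emph{embedding} of $g\colon V\to S$ consists of an $\A^n$-torsor $P\to S$, a wide open $W\subset P$, and an identification of $V$ with the zero locus of a section of a vector bundle $N$ of rank $c$ on $W$. Such a morphism $g$ is admissible.

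Let $\pi\colon\bar P\to S$ be the projective completion of $P$. Over an affinoid, $\Lambda_V/p$ is the filtered colimit of its sheaves of sections with supports in the members of $\Phi(V)$, by Theorem~\ref{charts}. Since $\pi$ is qcqs, it follows that $g_c\Lambda\simeq\pi_*\Lambda_V$. For any $\Lambda$-module $M$ on $S$ satisfying the formula of Lemma~\ref{etale}(i), let $\epsilon_M\colon\pi_*\pi^*M\tw n\to M$ be the coefficient of $\xi^n$.

\begin{lemma}\label{duality}
The assignment $\beta\mapsto\epsilon\circ\pi_*\beta$ is an equivalence, compatible with base change,
\[\Gamma_V(W,\Lambda\tw{m+n})=\Hom_\Lambda(\Lambda_V,\Lambda\tw{m+n})\xrightarrow{\sim}\Biv^m(g).\]
\end{lemma}

\begin{proof}
Both sides are sheaves in $S$, so we may assume that $\bar P=\PP^n_S$. Let $q_1,q_2$ be the projections of $\bar P\times_S\bar P$, and $\Delta$ the diagonal. It is the zero locus of a section of the exterior tensor product of $\cO(1)$ and the universal quotient bundle. Pulling back the Thom class gives $\delta\colon\Lambda_\Delta\to\Lambda\tw n$. The image of $\delta$ without supports is $\sum_i\xi_1^i\xi_2^{n-i}$, so applying $\epsilon$ along either projection gives $1$.

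Let $M'$ be $\Lambda_V$ or a twist of $\Lambda$ on $\bar P$. The natural map $q_2^*M'\otimes\Lambda_\Delta\to\Delta_*M'$ is an equivalence on stalks. So $\delta$ induces a map
\[\eta_{M'}\colon M'\simeq q_{1*}(q_2^*M'\otimes\Lambda_\Delta)\to q_{1*}q_2^*M'\tw n=\pi^*\pi_*M'\tw n,\]
which is natural for all maps between such sheaves. The last equality holds tautologically, because we work on the big site.

We check the two triangle identities. For $M$ a twist of $\Lambda$, the composite $\pi^*\epsilon_M\circ\eta_{\pi^*M}$ is multiplication by the image of $\delta$ under $\epsilon$ along $q_1$. It is thus the identity. Next, $\pi q_1=\pi q_2$ gives $\pi_*\pi^*\pi_*M'=\pi_*q_{2*}q_2^*M'$. So $\epsilon_{\pi_*M'}$ is defined, by Lemma~\ref{etale}(i) for $q_2$. The composite $\epsilon_{\pi_*M'}\circ\pi_*\eta_{M'}$ is obtained by applying $\pi_*$ to
\[M'\simeq q_{2*}(q_2^*M'\otimes\Lambda_\Delta)\xrightarrow{\delta}q_{2*}q_2^*M'\tw n\xrightarrow{\epsilon}M',\]
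which is again the identity. By naturality of $\eta$ and $\epsilon$, the assignment $\alpha\mapsto\pi^*\alpha\circ\eta_{\Lambda_V}$ is the required inverse.
\end{proof}

We write $\cyc(g)\in\pi_0\Biv^{c-n}(g)$ for the image of the pullback of $\thom(N)$ along the given section. A priori it depends on the embedding.

\begin{lemma}\label{embedded}
For every embedding of $g$ we have $\tau(g)=\Td(N)^{-1}\cyc(g)$.
\end{lemma}

\begin{proof}
First let $z$ be the zero section of $N$, regarded as a map to $\PP(N\oplus\cO)$. Then $\tau(z)$ is a cohomology class with supports. By Theorem~\ref{tau}(i), its image without supports is $\ch(z_*\cO)$. The Koszul resolution and the splitting principle give
\[\ch(z_*\cO)=c_c(N(1))\Td(N(1))^{-1}.\]
By Lemma~\ref{etale}(iii), $\tau(z)=\Td(N)^{-1}\thom(N)$. By base change, the lemma holds for the closed immersion $V\to W$.

Next let $\rho\colon P\to S$ be the projection. By Lemmas~\ref{duality} and~\ref{etale}(ii), $\tau(\rho)=u\cdot\cyc(\rho)$ for some $u\in H(S)$. We may compute $u$ after base change along $\rho$, so we may assume that $P=\A^n_S$. Apply Theorem~\ref{tau}(iii) to its zero section. This gives $1=\tau(\mathrm{id})=u\cdot\epsilon(\xi^n)=u$.

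The general case follows by restricting to $W$ and composing.
\end{proof}

The following is the adic version of the construction of Khan and Rydh, see \cite[\S1.4]{Kh}.

\begin{construction}
Let $f\colon X\to Y$ be admissible of virtual dimension $d$. Define a stack $\cD$ over $Y\times\A^1$ as follows. A $T$-point of $\cD$ consists of a morphism $T\to Y$, a function $t$ on $T$ with zero locus $T_0$, and a $Y$-morphism $x\colon T_0\to X$. Restriction to $T_0$ defines
\[F\colon X\times\A^1\to\cD.\]
The fibre of $F$ over $t=1$ is $f$. For $t=0$, the ring of $T_0$ is the trivial square-zero extension $\cO(T)\oplus\cO(T)[1]$. So the fibre of $F$ over $t=0$ is the zero section $X\to\cN$, where $\cN$ is the stack over $X$ of sections of $\TT_f[1]$.
\end{construction}

Suppose that $Y$ is affinoid, and let $U=\{h_1=\dots=h_c=0\}\subset W\subset\A^n_Y$ be a chart of $X$. The condition that $x$ factor through $U$ defines a wide open $\cD_U\subset\cD$. Let $F_U\colon U\times\A^1\to\cD_U$ be the induced map.

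\begin{lemma}\label{localD}
The morphism $F_U$ has an embedding which identifies $U\times\A^1$ with the zero locus of $s$ on
\[D=\{(w,t,s)\in W\times\A^1\times\A^c: h(w)=ts\}.\]
The morphism $F$ is admissible of virtual dimension $d$.
\end{lemma}

\begin{proof}
Let $P\to\cD_U$ parametrize the lifts $w\in\cO(T)^n$ of the coordinates of $x$, which lie in $\cO(T_0)^n$. The fibre of $\cO(T)\to\cO(T_0)$ is $\cO(T)$, so $P$ is an $\A^n$-torsor. Consider the wide open of $P$ on which $w\in W$. There, the datum of $x$ amounts to a null-homotopy of $h(w)$ in $\cO(T_0)^c$. This is a tuple $s$ together with an identification $h(w)=ts$. So this wide open is $D$, and $U\times\A^1$ is given by $s=0$.

Consequently, a base change $V\to T$ of $F$ is covered by wide opens which are partially proper and lci over $T$. The valuative criterion for $V$ follows, because these opens are wide. The map $V\to X_T$ is quasi-separated over each chart, so $V$ is quasi-separated. Finally, the geometric fibres of $F$ are fibres of $f$ or of $X\to\cN$. So the bound on the ranks of $\pi_0\LL_f$ also works for $F$. Admissibility for general $Y$ follows by base change.
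\end{proof}

The next lemma is the geometric core of the paper. In algebraic geometry it would be an instance of Braden's hyperbolic localization theorem \cite{Br}, for the action with weight $1$ on $t$ and weight $-1$ on $s$. We give a direct proof that also works in the residue characteristic.

\begin{lemma}\label{braden}
Let $D_0=U\times\A^c$ be the fibre of $D$ over $t=0$. Restriction induces an equivalence
\[\Gamma_{\{s=0\}}(D,\Lambda\tw m)\xrightarrow{\sim}\Gamma_{\{s=0\}}(D_0,\Lambda\tw m).\]
\end{lemma}

\begin{proof}
We omit the twist. Let $Q=W\times\A^1\times\PP^c$, with homogeneous coordinates $[s_0:s]$ on the last factor. Consider the locally closed subset
\[G=\{t\ne0,\ s_0h=ts\}\subset Q.\]
On $G$ we have $s_0\neq0$, so $G=D\setminus D_0$. By excision, the fibre of the restriction map is $\Gamma_{\{s=0\}}(Q,\Lambda_G)$. It suffices to show that $\Lambda_G$ has no cohomology on $Q$ and none on $Q^\circ=\{s\ne0\}$.

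Push $\Lambda_G$ forward along the proper map $Q\to W\times\A^1$. The stalks over $t=0$ vanish, and $G$ maps isomorphically onto $\{t\neq0\}$. Hence
\[\Gamma(Q,\Lambda_G)=\fib\bigl(\Gamma(W\times\A^1,\Lambda)\to\Gamma(W\times\{0\},\Lambda)\bigr),\]
which vanishes by Lemma~\ref{etale}(ii).

For $Q^\circ$, let $\widetilde W\subset W\times\PP^{c-1}$ be defined by $h\wedge s=0$, and let $E\subset\widetilde W$ be defined by $h=0$. Let $\mathcal L\subset Q^\circ$ be defined by $h\wedge s=0$ and $s_0h=ts$. Only the classical quotients of these spaces matter. On the locus $s_i=1$, the equations $s_0h=ts$ reduce to $t=s_0h_i$. So $\mathcal L$ is a line bundle over $\widetilde W$ with fibre coordinate $s_0$. The set $G\cap Q^\circ$ is the locus $s_0h_i\ne0$ in $\mathcal L$, that is, the complement of the zero section and of $\mathcal L|_E$. Thus $\Gamma(Q^\circ,\Lambda_G)$ is the total fibre of the square
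\[
\begin{tikzcd}
\Gamma(\mathcal L,\Lambda)\arrow[r]\arrow[d]&\Gamma(\widetilde W,\Lambda)\arrow[d]\\
\Gamma(\mathcal L|_E,\Lambda)\arrow[r]&\Gamma(E,\Lambda).
\end{tikzcd}
\]
Both rows are equivalences by Lemma~\ref{etale}(ii).
\end{proof}

\begin{theorem}[Rigidity]\label{rigidity}
Let $f\colon X\to Y$ be admissible of virtual dimension $d$. There is a unique class $[F]\in\pi_0\Biv^{-d}(F)$ which restricts to $\cyc(F_U)$ for every affinoid $T\to Y$ and every chart $U\subset X_T$. For every $j$, multiplication by this class is an equivalence
\[\Gamma(X,\Lambda\tw j)\xrightarrow{\sim}\Biv^{j-d}(F).\]
\end{theorem}

\begin{proof}
Assume first that $Y$ is affinoid. Since direct images with compact supports form a cosheaf,
\[\mathcal B^j\colon U\mapsto\Biv^{j-d}(U\times\A^1\to\cD)\]
is a sheaf on the wide opens of $X$. The stalks of $(F|_{U\times\A^1})_c\Lambda$ vanish outside the wide open $\cD_U$. So this object is the extension by zero of $(F_U)_c\Lambda$, and $\mathcal B^j(U)=\Biv^{j-d}(F_U)$.

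Let $U$ be a chart, so that $d=n-c$. Lemmas~\ref{duality}, \ref{localD}, \ref{braden} and~\ref{etale}(iii) give
\[\mathcal B^j(U)\simeq\Gamma_{\{s=0\}}(D,\Lambda\tw{j+c})\simeq\Gamma_{\{s=0\}}(U\times\A^c,\Lambda\tw{j+c})\simeq\Gamma(U,\Lambda\tw j).\]
These equivalences are linear over the cohomology of $U$, and they send $\cyc(F_U)$ to $1$.

In particular, $\mathcal B^0(U)$ has no positive homotopy groups, and $\pi_0\mathcal B^0(U)=H^0(U,\Z_p)$ is torsion free. The charts form a covering sieve. So $\mathcal B^0(X)$ has no positive homotopy groups either, and $\pi_0\mathcal B^0(X)=\varprojlim_U\pi_0\mathcal B^0(U)$.

By Lemma~\ref{embedded}, the class $\cyc(F_U)$ is rationally the restriction of the global class $\tau_{-d}(F)$. By torsion freeness, the classes $\cyc(F_U)$ are therefore independent of the coordinates and compatible with restriction. They glue to a unique class $[F]$. Multiplication by $[F]$ is a map of sheaves which is an equivalence on charts, hence an equivalence.

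For general $Y$, both sides are limits over the affinoids $T\to Y$. The classes just constructed are compatible with base change by uniqueness. They glue uniquely, because the spectra in which they live have no positive homotopy groups.
\end{proof}

\begin{definition}
The \emph{Gysin map} $[f]\colon f_c\Lambda\tw d\to\Lambda$ is the restriction of $[F]$ to $t=1$.
\end{definition}

By construction it commutes with arbitrary base change, and on a chart $U$ it restricts to $\cyc(f|_U)$. We used $K$-theory to check that the local classes glue, but the characterization of $[F]$ involves only Thom classes and the projective bundle formula.

\section{Grothendieck--Riemann--Roch}

We can now state the main theorem in its general form. Theorem~\ref{main} is the case where $f$ is proper and $X$ and $Y$ are adic spaces, after restriction to the small \'etale site.

\begin{theorem}[Grothendieck--Riemann--Roch]\label{GRR}
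Let $f\colon X\to Y$ be an admissible morphism of stacks, of virtual dimension $d$. Then $\tau(f)=\Td(\TT_f)\,[f]$. Consequently, for every $m$,
\[\ch_m\circ f_!=[f]\circ f_c\Bigl(\sum_{i+j=m+d}\Td_i(\TT_f)\ch_j\Bigr)\]
as maps $f_cK\to\Lambda\tw m$ in the isogeny category of $Y$.
\end{theorem}

By rigidity it is enough to work on the normal stack. There the only remaining difficulty is that $\LL_f$ need not have a global resolution. We produce one by a frame bundle construction, of the kind used to approximate classifying spaces.

\begin{lemma}\label{frames}
Let $X_r\to X$ be the stack of maps $\cO^r\to\LL_f$ which are surjective on $\pi_0$. Let $n_0$ bound the ranks of $\pi_0\LL_f$. Then $H^i(X,\Lambda(j))\to H^i(X_r,\Lambda(j))$ is injective for $i\le2(r-n_0)$.
\end{lemma}

\begin{proof}
We may assume that $r\ge n_0$. We show that the fibre of $\Gamma(X,\Lambda(j))\to\Gamma(X_r,\Lambda(j))$ lies in cohomological degrees greater than $2(r-n_0)$. This property passes to limits. So we may replace $X$ by an affinoid $T$ on which $\LL_f=[\cO^c\to\cO^n]$ with $n\le n_0$.

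The space $\A^{rn}_T$ of maps $\cO^r\to\cO^n$ is an $\A^{rc}$-torsor over the stack of all maps $\cO^r\to\LL_f$. The preimage of $X_r$ is the complement of a zero locus $Z$ of minors. By Lemma~\ref{etale}(ii), the fibre in question is $\Gamma_Z(\A^{rn}_T,\Lambda(j))$.

The set $Z$ consists of matrices of rank less than $n$. So the fibres of $g\colon Z\to T$ have dimension at most $rn-(r-n+1)$. By Lemma~\ref{duality},
\[\Gamma_Z(\A^{rn}_T,\Lambda(j))=\Hom_\Lambda(g_c\Lambda,\Lambda(j-rn)[-2rn]).\]
By Lemma~\ref{connectivity}, this lies in cohomological degrees at least $2(r-n+1)-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GRR}]
By Theorem~\ref{rigidity} there is a unique $u\in H(X)$ with $\tau(F)=u\,[F]$, and we saw in its proof that $u_0=1$. We claim that $u=\Td(\TT_f)$. By Lemma~\ref{frames}, it suffices to check this on $X_r$ for every $r$.

On $X_r$, the fibre of $\cO^r\to\LL_f$ is a vector bundle. Let $N$ be its dual. Then $\TT_f=[\cO^r\to N]$, so $\Td(\TT_f)=\Td(N)^{-1}$, and
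\[\cN\times_XX_r=[N/\A^r].\]
The base change of $F$ along $\cN\times_XX_r\to\cD$ is the zero section $z\colon X_r\to[N/\A^r]$. It has an embedding: $N\to[N/\A^r]$ is an $\A^r$-torsor, and $X_r\subset N$ is the zero locus of the tautological section.

By Lemmas~\ref{duality} and~\ref{etale}(iii), $H(z)$ is free over $H(X_r)$ on $\cyc(z)$. Base change and Lemma~\ref{embedded} give
\[u|_{X_r}\cdot[F]|_z=\tau(z)=\Td(N)^{-1}\cyc(z).\]
The terms of lowest degree show that $[F]|_z=\cyc(z)$ in $H(z)$. Hence $u|_{X_r}=\Td(N)^{-1}$, which proves the claim.

Restricting $\tau(F)=\Td(\TT_f)[F]$ to $t=1$ gives the first assertion. The second follows from Theorem~\ref{tau}(i).
\end{proof}

Finally, we compare our Gysin maps with those in the literature. This proves the last sentence of Theorem~\ref{main}.

\begin{corollary}\label{compare}
Let $f\colon X\to Y$ be proper and admissible.
\begin{enumerate}
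\item If $g\colon Y\to S$ is admissible, then $[gf]=[g]\circ g_c[f]$ in $H(gf)$.
\item If $f$ is a closed immersion of locally noetherian adic spaces, then $[f]$ is the cycle class of \cite{LRZ}.
\item If $f$ is a smooth morphism of locally noetherian adic spaces, then $[f]$ restricts on the small \'etale site to the trace of \cite{LRZ}.
\end{enumerate}
The comparisons (ii) and (iii) hold with $\Z/p^k$-coefficients for every $k$.
\end{corollary}

\begin{proof}
(i) Take the terms of lowest degree in Theorem~\ref{tau}(iii).

(ii) Here $\cD$ is the classical deformation space and $F$ is a regular immersion. The cycle class of $F$ commutes with the transversal base changes to $t=0$ and $t=1$. By Theorem~\ref{rigidity} it is a locally constant multiple of $[F]$. The factor is $1$, since at $t=0$ both classes are locally the Thom class. Now restrict to $t=1$.

(iii) The complex $f_*\Z/p^k(d)[2d]$ lies in cohomological degrees at most $0$. So a map from it to $\Z/p^k$ is determined by its stalks at geometric points of rank one. Both maps commute with base change, so we may assume that $X$ is connected over an algebraically closed field. By Poincar\'e duality \cite{LRZ}, the group $H^{2d}(X,\Z_p(d))\cong\Z_p$ is generated by the class of a point, which has trace $1$. By (i) and (ii), $[f]$ also sends this class to $1$.
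\end{proof}

Let $X$ and $Y$ be smooth and proper over a noetherian $S$. By (i), (iii) and linearity, $[f]$ is the transpose of $f^*$ for the Poincar\'e pairings over $S$. It is thus the map $f_*$ of Theorem~\ref{old}. Since $\Td(\TT_f)=\Td(X)f^*\Td(Y)^{-1}$, that theorem is a special case of Theorem~\ref{GRR}.

\begin{remark}
The Gysin maps are integral, but we have proved their compatibility with composition, like the Riemann--Roch formula itself, only after inverting $p$. The power of $p$ needed in Theorem~\ref{GRR} can be chosen to depend only on $p$, $m$, $d$ and the bound $n_0$ on the ranks of $\pi_0\LL_f$. Otherwise, a countable disjoint union of morphisms would contradict the theorem. We have not determined the optimal power.
\end{remark}

\appendix
\section{Charts without boundary}

In this appendix we prove Theorem~\ref{charts}. The definition of an lci morphism gives an embedding near each point, and we need a single embedding near the whole closure of a point. We follow the gluing method that Temkin \cite{Te} developed over a field, and keep track of the equations.

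\begin{notation}\leavevmode
\begin{enumerate}
\item $V\to T$ is admissible with $\cO(T)=B\kos h$. We fix a ring of definition $B_0\subset B^+$ containing a pseudo-uniformizer $\varpi$.
\item $x\in V$ is a point of rank one, $k$ is its completed residue field, and $\kappa$ is the residue field of $k^\circ$. By the valuative criterion, the closure $Z$ of $x$ is the space of valuation rings of $\kappa$ containing the image of $B^+$. For finite $E\subset\kappa^\times$, let $Z\{E\}$ be the open subset of those containing $E$.
\item A subset of $Z$ is \emph{good} if it has an open neighbourhood in $V$ which is a zero locus of finitely many functions on an open subset of some $\A^n_T$.
\item A \emph{shrinking} of an affinoid $U\ni x$ is a subset $U\{|a_i|\le1\le|a_j'|\}$, for finitely many functions with $|a_i(x)|<1<|a_j'(x)|$.
\item A tuple of functions \emph{presents} $U$ if it identifies $U$ with a zero locus of finitely many functions on some $\B^r_T$.
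\end{enumerate}
\end{notation}

Distinct points of rank one are separated by inequalities as in (iv). So the intersection of all shrinkings of $U$ is the closure of $x$ in $U$. By compactness of the constructible topology, every open or constructible set containing this closure contains a shrinking. If $b$ presents $U$, then $(b,a)$ presents $U\{|a|\le1\}$ and $(b,a^{-1})$ presents $U\{|a|\ge1\}$.

\begin{lemma}\label{glue}
Let $Z'=Z\{E\}$ and $\lambda\in\kappa^\times$. If $Z_1=Z'\{\lambda\}$ and $Z_2=Z'\{\lambda^{-1}\}$ are good, then so is $Z'$.
\end{lemma}

\begin{proof}
Call a function defined at $x$ \emph{small} if its value in $k$ is bounded by $1$ for all valuations in $Z'$. This is an open condition on the value.

\emph{Step 1: presentations.} Take an embedding near $Z_1$ into an open $W\subset\A^n_T$, and rescale so that the coordinates have absolute value less than $1$ at $x$. On a shrinking of $\B^n_T$, the elements of $E$ and $\lambda$ lift to units $e$ and $f$. After shrinking further, $\{|e|\le1,\ |f|\le1\}$ is contained in $W$. Its preimage $U_1$ satisfies $U_1\cap Z=Z_1$. It is presented by a tuple $(b,f)$ in which all $b_i$ are small. Similarly there is $U_2$ with $U_2\cap Z=Z_2$, presented by $(c,g^{-1})$, where all $c_j$ are small and $g$ is a unit lifting $\lambda$. Shrinking preserves presentations of this form.

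\emph{Step 2: matching the overlaps.} The quasi-compact opens $U_1'=U_1\{|f|\ge1\}$, $U_2'=U_2\{|g|\le1\}$ and $U_1\cap U_2$ have the same intersection with $Z$. After shrinking $U_1$, we therefore have $U_1\cap U_2=U_1'\subset U_2'$. Choose a shrinking $U_{12}$ of $U_2'$ contained in $U_1'$. Since $f$ and $g$ are units, $\cO(U_i)$ has dense image in $\cO(U_i')$. Approximate the functions defining $U_{12}$ by functions on $U_1$ and by functions on $U_2$, and shrink both accordingly. We then have
\[U_1'=U_2'=U_1\cap U_2=U_{12}.\]

\emph{Step 3: making the presentations close.} Let $R$ be the image of $B_0\tw{y,s^{\pm1}}$ in the ring of functions on $U_{12}$, under $y\mapsto b$ and $s\mapsto f$. The set $\varpi R$ is open. So every function on $U_{12}$ is congruent mod $\varpi R$ to a function on $U_1$, and also to a function on $U_2$.

Choose $f'\equiv f$ on $U_2$ and put $u=f'/g$. Replace $U_2$ by $U_2\{|u|=1\}$, which changes neither $U_{12}$ nor $U_2\cap Z$. The new $U_2$ is presented by $(c,u,u^{-1},g^{-1})$, hence also by $(c,u,u^{-1},f'^{-1})$. So we may assume that $g\equiv f$.

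Next, for each $b_i$ choose $c_i'\equiv b_i$ on $U_2$, and for each $c_j$ choose $b_j'\equiv c_j$ on $U_1$. These functions are small. Impose $|c_i'|\le1$ on $U_2$ and $|b_j'|\le1$ on $U_1$, and adjoin them to the presentations. This changes neither $U_{12}$ nor $U_i\cap Z$, and it can only enlarge $R$. After reordering, $b$ and $c$ have the same length $r$, and $b\equiv c$ and $f\equiv g$ mod $\varpi R$.

\emph{Step 4: gluing the coordinates.} Lift $c$ and $g$ to $y'\equiv y$ and $s'\equiv s$ mod $\varpi$ in $B_0\tw{y,s^{\pm1}}$. This ring is the sum of its subrings $B_0\tw{y,s}$ and $B_0\tw{y',s'^{-1}}$, since this holds mod $\varpi$ and all three rings are complete. Write
\[y-y'=\varpi(\beta-\gamma),\qquad s-s'=\varpi(\beta_0-\gamma_0)\]
accordingly. Evaluate $\beta,\beta_0$ at $(b,f)$ and $\gamma,\gamma_0$ at $(c,g^{-1})$. The tuples $(b-\varpi\beta,\ f-\varpi\beta_0)$ and $(c-\varpi\gamma,\ g-\varpi\gamma_0)$ agree on $U_{12}$. They glue to a morphism
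\[\phi\colon U_1\cup U_2\to\B^r_T\times\A^1.\]
The preimages of $\{|s|\le1\}$ and $\{|s|\ge1\}$ are $U_1$ and $U_2$. In the coordinates $(y,s)$ and $(y,s^{-1})$ respectively, $\phi$ differs from the given presentations by endomorphisms of the polydisc congruent to the identity mod $\varpi$. These are automorphisms. So $\phi$ is a zero locus over each of the two halves.

\emph{Step 5: gluing the equations.} Let $\Omega=\B^r_T\times\{|\varpi|\le|s|\le|\varpi|^{-1}\}$, with halves $\Omega_1,\Omega_2$ and intersection $\Omega_{12}$. Put $\mathcal I=\fib(\cO\to\phi_*\cO)$. The equations over $\Omega_i$ give a generating tuple $h^{(i)}$ of $\pi_0\mathcal I(\Omega_i)$, which is a basis of its fibre at $\phi(x)$. Hence $h^{(1)}=Mh^{(2)}$ on $\Omega_{12}$, for a square matrix $M$ which is invertible at $\phi(x)$. After shrinking $\Omega$, it is invertible on $\Omega_{12}$.

By density there is a matrix $M'$ over $\cO(\Omega)$ with $M'M$ close to $1$. Cartan's lemma, applied to a lift of $M'M$ to a ring of convergent Laurent series, gives $M'M=M_1^{-1}M_2$ with $M_i$ invertible over $\cO(\Omega_i)$. The tuples $M_1M'h^{(1)}$ and $M_2h^{(2)}$ agree on $\Omega_{12}$, so they glue to a tuple of sections of $\mathcal I$ on $\Omega$. Over the open set $\{\det M'\ne0\}$, the morphism $\phi$ is the zero locus of this tuple. This open set contains $\phi(Z')$, so $Z'$ is good.
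\end{proof}

\begin{proof}[Proof of Theorem~\ref{charts}]
Every point of $V$ lies in the closure $Z$ of a point $x$ of rank one. Since $V$ is lci, $Z$ is covered by good open subsets. Now $Z$ is the adic spectrum of the field $k$ with a suitable ring of integral elements. So this cover is refined by a standard rational cover \cite[\S2.4]{KL}, and then by the Laurent cover generated by the quotients of its generators. Thus there is a finite $E\subset\kappa^\times$ such that $Z\{a^{\pm1}:a\in E\}$ is good for every choice of signs. By Lemma~\ref{glue} and induction, $Z$ is good.

Choose an embedding of a neighbourhood of $Z$ as a zero locus in an open $W\subset\A^n_T$. We may take this neighbourhood inside any given wide open containing $x$. Rescale so that the coordinates have absolute value less than $1$ at $x$. The image of $Z$ is the whole closure of $x$ in $\A^n_T$. So $W$ contains a shrinking $\B^n_T\{|a_i|\le1\le|a_j'|\}$, and we include the coordinates among the $a_i$.

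Let $W'$ be the set of points whose generalization of rank one satisfies $|a_i|<1<|a_j'|$. It is a wide open of $\A^n_T$ contained in $W$. Its preimage is partially proper over $T$, hence wide in $V$, and so it is a chart containing $Z$. The set of points which themselves satisfy the strict inequalities contains $W'$. It is constructible in the shrinking and stable under specialization in $\A^n_T$. Its preimage is the required member of $\Phi(V)$.
\end{proof}

\begin{thebibliography}{SGA6}
\bibitem[And]{And} G.~Andreychev, \emph{$K$-Theorie adischer R\"aume}, dissertation, Bonn, 2023, arXiv:2311.04394.
\bibitem[BCM]{BCM} B.~Bhatt, D.~Clausen, A.~Mathew, \emph{Remarks on $K(1)$-local $K$-theory}, Selecta Math. 26 (2020).
\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[CM]{CM} D.~Clausen, A.~Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
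\bibitem[CMM]{CMM} D.~Clausen, A.~Mathew, M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).
\bibitem[CS1]{CS1} D.~Clausen, P.~Scholze, \emph{Lectures on analytic geometry}, lecture notes, Bonn, 2020.
\bibitem[CS2]{CS2} D.~Clausen, P.~Scholze, \emph{Condensed mathematics and complex geometry}, arXiv:2605.11731.
\bibitem[DYZ]{DYZ} C.~Dahlhausen, C.~Yaylali, Y.~Zhou, \emph{Representability of continuous $K$-theory in rigid analytic motivic $\A^1$-homotopy theory}, arXiv:2608.06209.
\bibitem[Ef1]{Ef1} A.~Efimov, \emph{$K$-theory and localizing invariants of large categories}, arXiv:2405.12169.
\bibitem[Ef2]{Ef2} A.~Efimov, \emph{Localizing invariants of inverse limits}, arXiv:2502.04123.
\bibitem[FM]{FM} W.~Fulton, R.~MacPherson, \emph{Categorical framework for the study of singular spaces}, Mem. Amer. Math. Soc. 243 (1981).
\bibitem[GR]{GR} O.~Gabber, L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
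\bibitem[Hu]{Hu} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
\bibitem[Kh]{Kh} A.~A.~Khan, \emph{Intersection theory on derived stacks}, arXiv:1909.01332.
\bibitem[KL]{KL} K.~Kedlaya, R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).
\bibitem[LRZ]{LRZ} S.~Li, E.~Reinecke, B.~Zavyalov, \emph{Relative Poincar\'e duality in nonarchimedean geometry}, arXiv:2410.08200.
\bibitem[LT]{LT} M.~Land, G.~Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).
\bibitem[PY]{PY} M.~Porta, T.~Y.~Yu, \emph{Non-archimedean Gromov--Witten invariants}, arXiv:2209.13176.
\bibitem[RC]{RC} J.~E.~Rodr\'iguez Camargo, \emph{The analytic de Rham stack in rigid geometry}, arXiv:2401.07738.
\bibitem[SGA6]{SGA6} P.~Berthelot, A.~Grothendieck, L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225, Springer, 1971.
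\bibitem[Te]{Te} M.~Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).
\bibitem[Th]{Th} R.~W.~Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. 18 (1985).
\bibitem[Za]{Za} B.~Zavyalov, \emph{Poincar\'e duality in abstract 6-functor formalisms}, arXiv:2301.03821.
\end{thebibliography}

\end{document}
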